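\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\calclayout

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}[1]{\mathscr{P}(#1)}
\newcommand{\Dom}[1]{\mathscr{D}(#1)}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Mid}{\operatorname{Mid}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\BM}{\mathrm{BM}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Tensorization of curvature-dimension conditions]{Tensorization of curvature-dimension conditions without non-branching assumptions}
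\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of two $\CD(K,\infty)$ spaces is a $\CD(K,\infty)$ space, with no assumption on the branching of geodesics.
The result holds on extended Polish spaces, for countable products of probability spaces, and for the entropic condition $\CD^e(K,N)$.
We also prove that $\CD^e(K,N)$ and the reduced condition $\CD^*(K,N)$ are equivalent on arbitrary metric measure spaces.
As an application, $\CD(0,N)$ and $\CD^*(K,N)$ tensorize as well.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we show that synthetic lower bounds on the Ricci curvature pass to products, whether or not geodesics branch.
These bounds were introduced by Lott and Villani \cite{LV} and by Sturm \cite{Sturm1,Sturm2}, and they are properties of the geodesics of the Wasserstein space.
A space $(X,\sfd,\mm)$ satisfies $\CD(K,\infty)$ if any two measures of finite entropy are joined by a geodesic of $(\Prob{X},W_2)$ along which the entropy satisfies the $K$-convexity inequality.
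The conditions $\CD(K,N)$ of \cite{Sturm2}, $\CD^*(K,N)$ of \cite{BS} and $\CD^e(K,N)$ of \cite{EKS} also encode an upper bound $N$ on the dimension.

Our starting point is the work of Lisini \cite{Lisini07,Lisini16}, where absolutely continuous curves and geodesics of measures are represented as superpositions of curves of the base space.
The setting of \cite{Lisini16} is that of the extended Polish spaces, which were introduced in \cite{AGSheat} in order to study the heat flow and the $\CD(K,\infty)$ condition.
Their model, the Wiener space, is a countable product of Gaussian lines.
One is therefore led to ask whether geodesics with convex entropy can be built on a product from those of its factors. This is the tensorization problem.

The known positive answers exclude branching.
They are due to Sturm \cite[Proposition 4.16]{Sturm1} for $\CD(K,\infty)$, to Bacher and Sturm \cite{BS} for $\CD^*(K,N)$, and to Deng and Sturm \cite{DS} for $\CD(K,N)$.
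The Riemannian conditions tensorize by \cite{AGSrcd,AGSbe,EKS}, and the spaces satisfying them are essentially non-branching by \cite{RS}.
In Sturm's argument a transport is approximated by a sum of product transports, and the absence of branching keeps the pieces apart at intermediate times.
This hypothesis is not stable under measured Gromov--Hausdorff convergence, and there are $\CD$ spaces in which it fails badly, see \cite{Magnabosco}.
For the local-to-global property, which was proved in \cite{Sturm1} under the same hypothesis, Rajala \cite{RajalaLG} showed that it cannot be removed.
To our knowledge, it has remained unknown whether it can be removed for tensorization.

We prove the following results.
\begin{itemize}
\item The product of a $\CD(K,\infty)$ space with a $\CD(K,\infty)$ space is $\CD(K,\infty)$, and the same is true for countably many factors with probability reference measures.
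The product of a $\CD^e(K,N_1)$ space with a $\CD^e(K,N_2)$ space is $\CD^e(K,N_1+N_2)$ (Theorem \ref{th:main}).
\item For $1<N<\infty$ the conditions $\CD^e(K,N)$ and $\CD^*(K,N)$ are equivalent to each other and to an inequality of Brunn--Minkowski type.
For $K=0$ the definitions of Sturm and of Lott--Villani coincide (Theorem \ref{th:equiv}).
For essentially non-branching spaces, results of this kind are in \cite[Theorem 3.12]{EKS} and \cite{MPR}.
\item Consequently $\CD(0,N)$ and $\CD^*(K,N)$ tensorize on all metric measure spaces (Corollary \ref{cor:renyi}).
\end{itemize}
We do not settle the case of the non-reduced condition $\CD(K,N)$ with $K\neq0$ and $N<\infty$: for such factors we obtain the reduced condition on the product.

The proof of the main theorem does not cut the transport into pieces.
We move first the coordinate in $X$ and then the coordinate in $Y$, through an intermediate measure of least entropy, and we use the hypothesis on the fibres during each of the two movements.
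We then return to a true midpoint by means of an information inequality for optimal plans (Lemma \ref{lemma:exchange}), which holds for every cost of the form $c_X+c_Y$.

Section \ref{sec:notation} contains the definitions and this inequality.
Section \ref{sec:main} is devoted to the main theorem.
In Section \ref{sec:renyi} we compare the finite dimensional conditions and apply the main theorem to them.

\section{Notation and preliminary results}\label{sec:notation}
\subsection{Extended Polish spaces and their products}
As in \cite{AGSheat,Lisini16}, an extended Polish space is a triple $(X,\tau,\sfd)$ such that:
\begin{itemize}
\item[(i)] $(X,\tau)$ is a Polish space;
\item[(ii)] $\sfd:X\times X\to[0,+\infty]$ satisfies the axioms of a distance and is complete;
\item[(iii)] convergence for $\sfd$ implies convergence for $\tau$;
\item[(iv)] $\sfd$ is $\tau\times\tau$-lower semicontinuous.
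\end{itemize}
Compact sets, Borel sets and the narrow topology of the space $\Prob{X}$ of probability measures refer to $\tau$.
A finite or countable product of extended Polish spaces is given the product topology and the distance
$\sfd=(\sum_i\sfd_i^2)^{1/2}$. It is again an extended Polish space: (ii) and (iv) follow from Fatou's lemma for series.

We often describe a measure on a product as the law of a family of random variables.
Two laws with a common marginal can be glued along it, by making the remaining variables conditionally independent \cite[Lemma 5.3.2]{AGSbook}.

\subsection{The extended Wasserstein space}
For $\mu_0,\mu_1\in\Prob{X}$, the quantity $W_2^2(\mu_0,\mu_1)\in[0,+\infty]$ is the minimum of $\int\sfd^2\,d\gamma$ among the plans $\gamma$ with marginals $\mu_0,\mu_1$.
The function $W_2$ is narrowly lower semicontinuous.
When it is finite, the optimal plans form a narrowly compact set, and their normalized restrictions are optimal.

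We use the following facts from \cite[Section 2.6, Theorems 3.1 and 4.2]{Lisini16}.
The space $(\Prob{X},W_2)$ is complete, and convergence for $W_2$ implies narrow convergence.
Every geodesic $(\mu_t)$ of this space is the family of the laws of $u(t)$, where $u$ is a random geodesic of $(X,\sfd)$ and the law of $(u(0),u(1))$ is optimal.
Here and below geodesics are defined on $[0,1]$ and have finite constant speed.

Let $W:=W_2(\mu_0,\mu_1)<+\infty$. A \emph{midpoint} of $\mu_0,\mu_1$ is a measure at distance $W/2$ from both.
A measure $\mu$ is a midpoint if and only if there are random variables $z_0,z,z_1$ with laws $\mu_0,\mu,\mu_1$ such that
\begin{equation}\label{triple}
\E\,\sfd^2(z_0,z)+\E\,\sfd^2(z,z_1)\leq W^2/2.
\end{equation}
Indeed, since $\sfd^2(z_0,z_1)\leq2\sfd^2(z_0,z)+2\sfd^2(z,z_1)$, inequality \eqref{triple} can only hold as an equality.
In that case the law of $(z_0,z_1)$ is optimal and $\sfd(z_0,z)=\sfd(z,z_1)=\sfd(z_0,z_1)/2$ almost surely.
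The other implication follows by gluing two optimal plans.

\subsection{Entropy and mutual information}
We denote by $\mathcal H(\mu|\nu)\in[0,+\infty]$ the relative entropy of two probability measures.
It is jointly narrowly lower semicontinuous, it does not increase under push forward, it satisfies the chain rule, and its sublevels for fixed $\nu$ are compact (see \cite{DE}).
The mutual information $I(x;y)$ of two random variables is the relative entropy of their joint law with respect to the product of their laws.
It is therefore a lower semicontinuous function of the joint law, and it does not increase when Borel maps are applied to $x$ and to $y$.

An \emph{extended metric measure space} is an extended Polish space with a nonzero Borel measure $\mm$ satisfying the growth assumption of \cite{AGSheat}:
there is a Borel, $\sfd$-Lipschitz function $V:X\to[0,+\infty)$, bounded on compact sets, such that
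\begin{equation}\label{growth}
c_V:=\int_Xe^{-V^2}\,d\mm<+\infty.
\end{equation}
For finite $\mm$ one can take $V=0$.
On a $\CD(K,\infty)$ metric measure space in the sense of Sturm one can take a multiple of the distance from a point, by \cite[Theorem 4.24]{Sturm1}.

Let $\tilde\mm:=c_V^{-1}e^{-V^2}\mm$. If $\int V^2\,d\mu<+\infty$, we set
\begin{equation}\label{defent}
\Ent(\mu):=\mathcal H(\mu|\tilde\mm)-\int_XV^2\,d\mu-\log c_V\in(-\infty,+\infty].
\end{equation}
This equals $\int\rho\log\rho\,d\mm$ if $\mu=\rho\mm$, and $+\infty$ if $\mu$ is not absolutely continuous.
We denote by $\Dom{X}$ the set of $\mu$ with $\int V^2\,d\mu<+\infty$ and $\Ent(\mu)<+\infty$.
The map $\mu\mapsto\|V\|_{L^2(\mu)}$ is $W_2$-Lipschitz, so $\Ent$ is lower semicontinuous for $W_2$.

On a product $X\times Y$ we use the measure $\mm_X\otimes\mm_Y$ and $V^2:=V_X^2+V_Y^2$.
Writing $\Ent(x,y)$ for the entropy of the law of $(x,y)$, the chain rule gives
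\begin{align}
\Ent(x,y)&=\Ent(x)+\Ent(y)+I(x;y),\label{chain1}\\
\Ent(x,y)&=\Ent(\lambda)+\int_Y\Ent(\mu^y)\,d\lambda(y),\label{chain2}
\end{align}
where $\lambda$ is the law of $y$ and $\mu^y$ is the conditional law of $x$.
The negative part of the last integrand is integrable by \eqref{defent}.

\subsection{The entropic curvature-dimension condition}
For $t\in(0,1)$ and $\kappa<\pi^2$ let
$$\sigma_t(\kappa):=\frac{\sin(t\sqrt\kappa)}{\sin\sqrt\kappa},$$
which means $t$ for $\kappa=0$ and a quotient of hyperbolic sines for $\kappa<0$.
For $\kappa\geq\pi^2$ let $\sigma_t(\kappa):=+\infty$. The function $\sigma_t:\R\to(0,+\infty]$ is continuous and non-decreasing.

Let $K\in\R$ and $N\in[1,+\infty]$. The space satisfies $\CD^e(K,N)$ if any $\mu_0,\mu_1\in\Dom{X}$ with $W:=W_2(\mu_0,\mu_1)<+\infty$ are joined by a geodesic such that $E_t:=\Ent(\mu_t)$ satisfies, for all $t\in(0,1)$,
\begin{align*}
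e^{-E_t/N}&\geq\sigma_{1-t}(KW^2/N)\,e^{-E_0/N}+\sigma_t(KW^2/N)\,e^{-E_1/N}&&\text{if }N<\infty,\\
E_t&\leq(1-t)E_0+tE_1-\tfrac K2t(1-t)W^2&&\text{if }N=\infty.
\end{align*}
Thus $\CD^e(K,\infty)$ is another name for $\CD(K,\infty)$.

For $\delta,k\in\R$ we define
$$\Lambda_N(\delta,k):=N\log\cosh\frac{\delta}{2N}+N\log\big(2\sigma_{1/2}(k/N)\big),\qquad\Lambda_\infty(\delta,k):=\frac k8,$$
so that, for $N<\infty$,
\begin{equation}\label{identity}
N\log\Big(\sigma_{1/2}(k/N)\big(e^{-a/N}+e^{-b/N}\big)\Big)=-\frac{a+b}2+\Lambda_N(a-b,k).
\end{equation}
At $t=1/2$ both the inequalities above become
\begin{equation}\label{midineq}
\Ent(\mu_{1/2})\leq\frac{E_0+E_1}2-\Lambda_N(E_0-E_1,KW^2).
\end{equation}
For $\kappa<\pi^2$ we have
$$2\sigma_{1/2}(\kappa)=\frac1{\cos(\sqrt\kappa/2)}=\prod_{j\geq1}\Big(1-\frac{\kappa}{(2j-1)^2\pi^2}\Big)^{-1}.$$
Hence $\log\sigma_{1/2}$ and $\Lambda_1$ are convex (compare \cite[Lemma 2.11]{EKS}).
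Moreover $\Lambda_1$ vanishes at the origin with gradient $(0,1/8)$, and $\Lambda_N(\delta,k)=N\Lambda_1(\delta/N,k/N)$.
It follows that, for all $N\leq N'$ and $N_1,N_2$ in $[1,+\infty]$,
\begin{gather}
\Lambda_N\geq\Lambda_{N'},\label{monotone}\\
\Lambda_{N_1}(\delta_1,k_1)+\Lambda_{N_2}(\delta_2,k_2)\geq\Lambda_{N_1+N_2}(\delta_1+\delta_2,k_1+k_2).\label{subadd}
\end{gather}

The next reduction is standard. It also shows that the condition does not depend on $V$.

\begin{lemma}\label{lemma:mid}
The following are equivalent:
\begin{itemize}
\item[(a)] the space satisfies $\CD^e(K,N)$;
\item[(b)] any $\mu_0,\mu_1\in\Dom{X}$ at finite distance have a midpoint satisfying \eqref{midineq};
\item[(c)] property {\rm(b)} holds for measures with bounded density and compact support.
\end{itemize}
\end{lemma}
\begin{proof}
Clearly (a) implies (c).

Assume (b). Taking successive midpoints we define $\mu_t$ for dyadic $t$, and by completeness we extend it to a geodesic.
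Let $N<\infty$. Since the entropy is never $-\infty$, we have $\kappa:=KW^2/N<\pi^2$.
If $t$ is an odd multiple of $h=2^{-n}$, the function $v_t:=e^{-E_t/N}$ satisfies
$$v_t\geq\frac{v_{t-h}+v_{t+h}}{2\cos(h\sqrt\kappa)}.$$
The function $\sigma_{1-t}(\kappa)v_0+\sigma_t(\kappa)v_1$ satisfies the same relation with equality.
By induction it is a lower bound for $v_t$ at dyadic times, and by semicontinuity at all times.
For $N=\infty$ one compares $E_t$ with the quadratic polynomial in the same way. This gives (a).

Assume (c), and let $\gamma$ be optimal between $\mu_0,\mu_1\in\Dom{X}$.
We restrict $\gamma$ to an increasing sequence of compact sets, with measure tending to one, on which the densities of $\mu_0,\mu_1$ are bounded, and we normalize.
The marginals $\mu_i^n$ satisfy $\mu^n_i\leq2\mu_i$ for large $n$ and converge to $\mu_i$.
By dominated convergence $\Ent(\mu^n_i)\to E_i$ and $W_2(\mu^n_0,\mu^n_1)\to W$.

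Let $\nu_n$ be the midpoints given by (c), and let $\omega_n$ be the laws of corresponding triples as in \eqref{triple}.
By \eqref{midineq}, \eqref{monotone} and \eqref{defent}, $\mathcal H(\nu_n|\tilde\mm)$ is bounded.
Along a subsequence, $\omega_n$ converges narrowly to some $\omega$, and the densities of $\nu_n$ converge weakly in $L^1(\tilde\mm)$ to that of the middle marginal $\nu$ of $\omega$.
By semicontinuity $\omega$ satisfies \eqref{triple}. So $\nu$ is a midpoint, and $\int\sfd^2(z_0,z)\,d\omega_n\to\int\sfd^2(z_0,z)\,d\omega$.
Since $\min\{\sfd^2,M\}$ is lower semicontinuous, for every $M>0$ we get
$$\limsup_{n\to\infty}\int(\sfd^2(z_0,z)-M)_+\,d\omega_n\leq\int(\sfd^2(z_0,z)-M)_+\,d\omega.$$
Thus $\sfd^2(z_0,z)$ is uniformly integrable with respect to $\omega_n$.
The same holds for $V^2(z_0)$, and therefore for $V^2(z)$, because $V$ is Lipschitz.
It follows that $\int V^2\,d\nu_n\to\int V^2\,d\nu$ and $\Ent(\nu)\leq\liminf_n\Ent(\nu_n)$.
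Passing to the limit in \eqref{midineq} we obtain (b).
\end{proof}

\subsection{An exchange inequality for optimal plans}
The next lemma is the main new ingredient. It involves neither a distance nor a reference measure.

\begin{lemma}\label{lemma:exchange}
Let $X,Y$ be Polish spaces, and let $c_X:X\times X\to[0,+\infty]$ and $c_Y:Y\times Y\to[0,+\infty]$ be lower semicontinuous.
Let $\alpha,\beta\in\Prob{X\times Y}$ have finite optimal transport cost for
$$c\big((x,y),(x',y')\big):=c_X(x,x')+c_Y(y,y').$$
Then there are random variables $(x,y)$ and $(x',y')$, with laws $\alpha$ and $\beta$, whose joint law is optimal for $c$ and satisfies
\begin{equation}\label{exchange}
I(x;y')+I(x';y)\leq I(x;y)+I(x';y').
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $X,Y$ are finite and that the costs are finite.
We use the entropic regularization of the transport problem (see \cite{Leonard}).
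For $\eps>0$ let $\gamma_\eps$ minimize $\sum c\gamma+\eps\sum\gamma\log\gamma$ among the plans from $\alpha$ to $\beta$.
Since $r\log r$ has slope $-\infty$ at $0$, the plan $\gamma_\eps$ is positive on $\supp\alpha\times\supp\beta$.
The Lagrange multiplier rule then gives
$$\gamma_\eps(x,y,x',y')=a(x,y)\,b(x',y')\,e^{-c_X(x,x')/\eps}\,e^{-c_Y(y,y')/\eps},$$
where $a$ and $b$ vanish outside $\supp\alpha$ and $\supp\beta$.
No factor contains both $x$ and $y'$, and no factor contains both $x'$ and $y$.
Hence, under $\gamma_\eps$, the variables $x,y'$ are conditionally independent given $(x',y)$, and the variables $x',y$ are conditionally independent given $(x,y')$.

Let $H$ denote the Shannon entropy and let $H_{\rm tot}:=H(x,y,x',y')$.
For each of the four variables $u$, let $h(u)$ be the conditional entropy of $u$ given the other three.
If $u,v$ are two of the variables and $w$ is the remaining pair, then
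$$H_{\rm tot}-H(w)=H(u|w)+H(v|u,w)\geq h(u)+h(v),$$
with equality when $u,v$ are conditionally independent given $w$. Therefore
\begin{align*}
2H_{\rm tot}-H(x,y')-H(x',y)&=h(x)+h(y)+h(x')+h(y')\\
&\leq2H_{\rm tot}-H(x,y)-H(x',y').
\end{align*}
As $I(u;v)=H(u)+H(v)-H(u,v)$, this is \eqref{exchange} for $\gamma_\eps$.
Any limit point of $\gamma_\eps$ as $\eps\to0$ is optimal and satisfies \eqref{exchange}.

Suppose next that $X,Y$ are Polish and that the costs are bounded and continuous.
On each of $X$ and $Y$ choose Borel maps $q_n$ with finite range that converge pointwise to the identity.
We let $q_n$ act on products coordinate by coordinate.
Let $\gamma_n$ be the plan just constructed between $(q_n)_\#\alpha$ and $(q_n)_\#\beta$.
Under $\gamma_n$ the left side of \eqref{exchange} is at most the sum of the mutual informations of $\alpha$ and $\beta$.
The marginals of $\gamma_n$ converge narrowly, so a subsequence of $\gamma_n$ converges to a plan $\gamma$ from $\alpha$ to $\beta$.
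By semicontinuity $\gamma$ satisfies \eqref{exchange}.
For any other plan $\gamma'$ we have $\int c\,d\gamma_n\leq\int c\circ q_n\,d\gamma'\to\int c\,d\gamma'$, so $\gamma$ is optimal.

In general, choose nonnegative bounded continuous costs $c_X^n\uparrow c_X$ and $c_Y^n\uparrow c_Y$, and let $\gamma_n$ be the plans obtained for their sums $c^n$.
Along a subsequence $\gamma_n\to\gamma$, and $\gamma$ satisfies \eqref{exchange}. For every $j$ and every plan $\gamma'$,
$$\int c^j\,d\gamma=\lim_{n\to\infty}\int c^j\,d\gamma_n\leq\liminf_{n\to\infty}\int c^n\,d\gamma_n\leq\int c\,d\gamma'.$$
Letting $j\to\infty$ we see that $\gamma$ is optimal.
\end{proof}

\begin{remark}
For a smooth optimal map $\nabla\varphi$ on $\R^n\times\R^m$ with quadratic cost, \eqref{exchange} is an integrated form of Fischer's inequality
$\det D^2\varphi\leq\det D^2_{xx}\varphi\,\det D^2_{yy}\varphi$.
In general \eqref{exchange} does not hold for every optimal plan: take $c=0$, and let $x=y'$ and $x'=y$ be two independent random bits.
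\end{remark}

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{th:main}
Let $K\in\R$.
\begin{itemize}
\item[(i)] Let $X$ and $Y$ be extended metric measure spaces satisfying $\CD^e(K,N_1)$ and $\CD^e(K,N_2)$, with $N_1,N_2\in[1,+\infty]$.
Then $X\times Y$ satisfies $\CD^e(K,N_1+N_2)$. In particular, the product of two $\CD(K,\infty)$ spaces satisfies $\CD(K,\infty)$.
\item[(ii)] Let $X_i$, $i\in\N$, be extended metric measure spaces satisfying $\CD(K,\infty)$, with $\mm_i(X_i)=1$.
Then $\prod_iX_i$, with the measure $\bigotimes_i\mm_i$, satisfies $\CD(K,\infty)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\mu_0,\mu_1\in\Dom{X\times Y}$ have entropies $E_0,E_1$ and distance $W<+\infty$.
By Lemma \ref{lemma:mid}, for (i) it is enough to construct a midpoint satisfying \eqref{midineq} with $N=N_1+N_2$.

{\bf Step 1. (Choice of the intermediate measure)}
We define
\begin{equation}\label{corner}
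E_*:=\inf\Ent(x_1,y_0),
\end{equation}
where the infimum is taken over all $\big((x_0,y_0),(x_1,y_1)\big)$ whose law is an optimal plan from $\mu_0$ to $\mu_1$.
The laws of $x_1$ and of $y_0$ are prescribed, and they have finite entropy by \eqref{chain1}.
So the problem amounts to minimizing $I(x_1;y_0)$.
Lemma \ref{lemma:exchange}, with $c_X=\sfd_X^2$ and $c_Y=\sfd_Y^2$, shows that $E_*$ is finite.
By compactness and semicontinuity the infimum is attained.
We fix a minimizing plan $\gamma$, and we call $\nu\in\Dom{X\times Y}$ the law of $(x_1,y_0)$ under $\gamma$.

{\bf Step 2. (Midpoints on the fibres)}
The measures $\mu_0$ and $\nu$ have the same marginal $\lambda$ on $Y$. Let $\mu_0^y$ and $\nu^y$ be their conditional laws on $X$.
By \eqref{chain2} these belong to $\Dom{X}$ for $\lambda$-a.e.\ $y$.
They are coupled by the conditional law of $(x_0,x_1)$ given $y_0=y$, so
\begin{equation}\label{wX}
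w_X:=\int_YW_2^2(\mu_0^y,\nu^y)\,d\lambda(y)\leq\int\sfd_X^2(x_0,x_1)\,d\gamma.
\end{equation}
For $\lambda$-a.e.\ $y$ the hypothesis on $X$ provides a measure $\omega^y\in\Prob{X^3}$ with first and third marginals $\mu_0^y,\nu^y$, which satisfies \eqref{triple} for this pair, and whose middle marginal satisfies \eqref{midineq} with $N=N_1$.
These requirements define a Borel set of pairs $(y,\omega^y)$.
By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris} we can choose $y\mapsto\omega^y$ to be $\lambda$-measurable.

Integrating in $y$, we obtain a law $P$ of variables $(x_0,x,x_1,y_0)$ such that $(x_0,y_0)$ has law $\mu_0$, $(x_1,y_0)$ has law $\nu$, and
\begin{equation}\label{costP}
\int\sfd_X^2(x_0,x)\,dP=\int\sfd_X^2(x,x_1)\,dP=w_X/4.
\end{equation}
Let $\alpha$ be the law of $(x,y_0)$. It is at finite distance from $\mu_0$, so it integrates $V^2$.
By \eqref{chain2} and Jensen's inequality for the convex function $\Lambda_{N_1}$,
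\begin{equation}\label{entalpha}
\Ent(\alpha)\leq\frac{E_0+E_*}2-\Lambda_{N_1}(E_0-E_*,Kw_X).
\end{equation}

The measures $\nu$ and $\mu_1$ have the same marginal on $X$, and we repeat the construction using the hypothesis on $Y$.
We obtain a number $w_Y\leq\int\sfd_Y^2(y_0,y_1)\,d\gamma$ and a law $Q$ of variables $(x_1,y_0,y,y_1)$ such that $(x_1,y_0)$ has law $\nu$, $(x_1,y_1)$ has law $\mu_1$, and
\begin{equation}\label{costQ}
\int\sfd_Y^2(y_0,y)\,dQ=\int\sfd_Y^2(y,y_1)\,dQ=w_Y/4.
\end{equation}
The law $\beta$ of $(x_1,y)$ satisfies
\begin{equation}\label{entbeta}
\Ent(\beta)\leq\frac{E_*+E_1}2-\Lambda_{N_2}(E_*-E_1,Kw_Y).
\end{equation}
In particular $\alpha,\beta\in\Dom{X\times Y}$. Gluing $P$ and $Q$ along $\nu$ gives a plan from $\alpha$ to $\beta$.
From \eqref{wX}, \eqref{costP} and \eqref{costQ} we deduce
\begin{equation}\label{distab}
W_2^2(\alpha,\beta)\leq\frac{w_X+w_Y}4,\qquad w_X+w_Y\leq W^2.
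\end{equation}

{\bf Step 3. (Exchange of the coordinates)}
We now discard the last plan, and we couple $\alpha$ and $\beta$ by Lemma \ref{lemma:exchange}.
This gives new variables $(x,y_0)$ and $(x_1,y)$, with laws $\alpha$ and $\beta$, such that
\begin{equation}\label{costnew}
\E\big[\sfd_X^2(x,x_1)+\sfd_Y^2(y_0,y)\big]=W_2^2(\alpha,\beta)
\end{equation}
and $I(x;y)+I(x_1;y_0)\leq I(x;y_0)+I(x_1;y)$.
Each of the four variables has finite entropy. Adding these four entropies to both sides and using \eqref{chain1}, we get
\begin{equation}\label{entexchange}
\Ent(x,y)+\Ent(x_1,y_0)\leq\Ent(\alpha)+\Ent(\beta).
\end{equation}
We adjoin a variable $x_0$ by gluing along $\alpha$, so that $(x_0,x,y_0)$ has the same law as under $P$.
We then adjoin $y_1$ by gluing along $\beta$, so that $(x_1,y,y_1)$ has the same law as under $Q$. Set
$$z_0:=(x_0,y_0),\qquad z:=(x,y),\qquad z_1:=(x_1,y_1).$$
The laws of $z_0$ and $z_1$ are $\mu_0$ and $\mu_1$. By \eqref{costP}, \eqref{costQ}, \eqref{costnew} and \eqref{distab},
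$$\E\,\sfd^2(z_0,z)+\E\,\sfd^2(z,z_1)=\frac{w_X}4+W_2^2(\alpha,\beta)+\frac{w_Y}4\leq\frac{w_X+w_Y}2\leq\frac{W^2}2.$$
This is \eqref{triple}, and it has three consequences: the law of $z$ is a midpoint of $\mu_0,\mu_1$; we have $w_X+w_Y=W^2$; and the law of $(z_0,z_1)$ is an optimal plan.

{\bf Step 4. (Proof of (i))}
The law of the new pair $(x_1,y_0)$ need not be $\nu$.
However, by Step 3 it is admissible in \eqref{corner}, so $\Ent(x_1,y_0)\geq E_*$.
We insert this bound, \eqref{entalpha} and \eqref{entbeta} in \eqref{entexchange}. The terms that are linear in $E_*$ cancel, and \eqref{subadd} gives
\begin{align*}
\Ent(z)&\leq\frac{E_0+E_1}2-\Lambda_{N_1}(E_0-E_*,Kw_X)-\Lambda_{N_2}(E_*-E_1,Kw_Y)\\
&\leq\frac{E_0+E_1}2-\Lambda_{N_1+N_2}(E_0-E_1,KW^2).
\end{align*}

{\bf Step 5. (Proof of (ii))}
We take $V=0$ on all the spaces. Let $\mu_0,\mu_1$ be measures on $\prod_iX_i$ with finite entropies $E_0,E_1$ and distance $W<+\infty$.
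For $j=0,1$ let $\mu_j^n$ be the product of the marginal of $\mu_j$ on the first $n$ factors with $\bigotimes_{i>n}\mm_i$.
Then $\mu_j^n\to\mu_j$ narrowly and $\Ent(\mu_j^n)\leq E_j$.
The distance $L_n:=W_2(\mu_0^n,\mu_1^n)$ equals the distance between the two marginals, so $L_n\leq W$.
By semicontinuity $L_n\to W$.

We apply (i) to the first $n$ factors and leave the other coordinates fixed.
This yields midpoints $\nu_n$ of $\mu_0^n,\mu_1^n$ with
$$\Ent(\nu_n)\leq\frac{E_0+E_1}2-\frac K8L_n^2.$$
Since the entropies are bounded, the sequence $\nu_n$ has a narrow limit point $\nu$.
By semicontinuity $W_2(\mu_j,\nu)\leq W/2$ for $j=0,1$, and $\nu$ satisfies \eqref{midineq} with $N=\infty$.
We conclude by Lemma \ref{lemma:mid}.
\end{proof}

\begin{remark}
For $K=0$ and probability reference measures, (i) also holds for the other homogeneous distances considered in \cite{Lisini16}, namely $W_p$ with $1<p\leq\infty$, if $X\times Y$ carries the $\ell^p$ product distance.
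For $p<\infty$ one replaces squares by $p$-th powers, the factor $1/4$ by $2^{-p}$, and $W^2/2$ by $2^{1-p}W^p$.
For $p=\infty$ one uses in Lemma \ref{lemma:exchange} the costs equal to $0$ where the distance is at most $r$ and to $+\infty$ elsewhere, with $r=W$ in Step 1 and $r=W/2$ in Step 3.
\end{remark}

\section{The conditions $\CD(0,N)$ and $\CD^*(K,N)$}\label{sec:renyi}
In this section $1<N<\infty$, $(X,\sfd)$ is a proper geodesic metric space with its metric topology, and \eqref{growth} holds with $V$ a multiple of the distance from a point.
This is no restriction for our purposes.
In a complete separable metric space with a locally finite measure, each of $\CD^*(K,N)$ and $\CD^e(K,N)$ implies that $\supp\mm$ is proper and geodesic, with at most exponential volume growth \cite{Sturm2,BS,EKS}, and we can replace $X$ by $\supp\mm$.

We write $\rho$, $\rho_t$ for the densities of the absolutely continuous parts of $\mu$, $\mu_t$, and we set
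$$R_N(\mu):=\int_X\rho^{1-1/N}\,d\mm.$$
Let $\mathscr U$ be the set of continuous convex functions $U:[0,+\infty)\to\R$ with $U(0)=0$.
For $U\in\mathscr U$ the functional $\int U(\rho)\,d\mm+U'(\infty)\mu^{\rm sing}(X)$ is narrowly lower semicontinuous on the probability measures of a compact set \cite[Appendix B]{LV}.
In particular $R_N$ is upper semicontinuous there.

The space satisfies $\CD^*(K,N)$ \cite{BS} if, for all $\mu_0,\mu_1\ll\mm$ with bounded support, there are an optimal plan $\gamma$ and a geodesic $(\mu_t)$ such that
\begin{equation}\label{cdstar}
R_{N'}(\mu_t)\geq\int\Big[\sigma_{1-t}\Big(\frac{K\sfd^2}{N'}\Big)\rho_0(x_0)^{-1/N'}+\sigma_t\Big(\frac{K\sfd^2}{N'}\Big)\rho_1(x_1)^{-1/N'}\Big]\,d\gamma
\end{equation}
for all $t\in(0,1)$ and $N'\in[N,\infty)$, where $\sfd=\sfd(x_0,x_1)$.
Letting $N'\to\infty$ we get $\int\rho_t\,d\mm\geq1$, so $\mu_t\ll\mm$ automatically.
For $K=0$ this is the condition $\CD(0,N)$ of \cite{Sturm2}.
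The formulation of \cite{LV} uses instead the class $\mathcal{DC}_N$ of all $U\in\mathscr U$ such that $s\mapsto s^NU(s^{-N})$ is convex on $(0,+\infty)$.

We say that the space satisfies $\BM(K,N)$ if any probability measures $\mu_0\leq C_0\mm$ and $\mu_1\leq C_1\mm$ with bounded support have a midpoint $\rho\mm$ such that
\begin{equation}\label{bm}
\mm(\{\rho>0\})^{1/N}\geq\sigma_{1/2}\Big(\frac{KW_2^2(\mu_0,\mu_1)}N\Big)\big(C_0^{-1/N}+C_1^{-1/N}\big).
\end{equation}
The left side is finite, so \eqref{bm} forces $KW_2^2(\mu_0,\mu_1)<N\pi^2$.
Estimates of this type are the basis of Rajala's density bounds \cite{RajalaDens}, and they are close to the strong Brunn--Minkowski inequality of \cite{MPR}.

We call a compact set $\Gamma\subset X\times X$ \emph{saturated} if every probability measure on $\Gamma$ is an optimal plan, and every optimal plan with the same marginals is again concentrated on $\Gamma$.
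The optimal plans between two measures with bounded support are concentrated on a saturated set.
Indeed, if $\varphi_0,\varphi_1$ are continuous Kantorovich potentials, one can take the subset of $\supp\mu_0\times\supp\mu_1$ where $\varphi_0(x_0)+\varphi_1(x_1)=\sfd^2(x_0,x_1)$.

An \emph{$s$-point} of a pair $(x_0,x_1)$ is a point $u(s)$, where $u$ is a geodesic from $x_0$ to $x_1$.
We denote by $\Mid(\Gamma)$ the set of the $\frac12$-points of the pairs of $\Gamma$.
For $0\leq s<t\leq1$ we set
$$\Gamma^{s,t}:=\{(u(s),u(t)):u\text{ is a geodesic and }(u(0),u(1))\in\Gamma\}.$$
These sets are compact.

\begin{lemma}\label{lemma:sat}
Let $\Gamma$ be saturated.
\begin{itemize}
\item[(a)] If $A,B\subset X$ are closed, then $\Gamma\cap(A\times B)$ is saturated.
\item[(b)] If $(x_0,x_1),(x_0',x_1')\in\Gamma$ have a common $s$-point $z$, with $0<s<1$, then $\sfd(x_0,x_1)=\sfd(x_0',x_1')$.
Moreover $(x_0,x_1')$ belongs to $\Gamma$ and has $z$ as an $s$-point.
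\item[(c)] The sets $\Gamma^{s,t}$ are saturated.
\end{itemize}
\end{lemma}
\begin{proof}
Property (a) is immediate. In (b), let $\ell,\ell'$ be the two distances.
We have $\sfd(x_0,x_1')\leq s\ell+(1-s)\ell'$ and $\sfd(x_0',x_1)\leq s\ell'+(1-s)\ell$, hence
$$\sfd^2(x_0,x_1')+\sfd^2(x_0',x_1)\leq\ell^2+\ell'^2-2s(1-s)(\ell-\ell')^2.$$
The plan giving mass $1/2$ to each of the two given pairs is optimal.
So $\ell=\ell'$, all the inequalities are equalities, and the crossed plan is optimal. It is therefore concentrated on $\Gamma$.

For (c), any probability measure on $\Gamma^{s,t}$ is the law of $(u(s),u(t))$ for a random geodesic $u$ with endpoints in $\Gamma$. Let $L^2:=\E\,\sfd^2(u(0),u(1))$.
We take an optimal plan with the same marginals, and we glue it with the laws of $(u(0),u(s))$ and $(u(t),u(1))$.
The resulting variables $(x_0,x,x',x_1)$ satisfy
$$L\leq\|\sfd(x_0,x_1)\|_{L^2}\leq sL+\|\sfd(x,x')\|_{L^2}+(1-t)L\leq L.$$
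Thus the given measure is optimal, and $(x_0,x_1)\in\Gamma$ almost surely.
By the equality case of Minkowski's inequality, the three consecutive distances are the fractions $s$, $t-s$, $1-t$ of $\sfd(x_0,x_1)$.
Hence $(x,x')\in\Gamma^{s,t}$ almost surely.
\end{proof}

In the next two statements we assume that
\begin{equation}\label{standing}
\BM(K,N)\text{ holds},\quad\Gamma\text{ is saturated},\quad k<N\pi^2,\quad K\sfd^2\geq k\text{ on }\Gamma.
\end{equation}
Given Borel functions $\rho_0,\rho_1:X\to[0,+\infty)$, we set
\begin{equation}\label{defJ}
J(x_0,x_1):=\Big(\sigma_{1/2}(k/N)\big(\rho_0(x_0)^{-1/N}+\rho_1(x_1)^{-1/N}\big)\Big)^N.
\end{equation}
We first find a decomposition into pieces whose midpoints cannot overlap, even if geodesics branch.
It is a continuous analogue of the decomposition associated with a minimum norm base in combinatorial optimization \cite{Fujishige}.

\begin{lemma}\label{lemma:volume}
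Assume \eqref{standing}. If $\gamma$ is a finite measure on $\Gamma$ whose marginals are bounded above by $\rho_0\mm$ and $\rho_1\mm$, then
$$\mm(\Mid(\Gamma))\geq\int J\,d\gamma.$$
\end{lemma}
\begin{proof}
By restriction and monotone convergence we can assume that $\rho_0(x_0)\geq\delta$ and $\rho_1(x_1)\leq1/\delta$ hold $\gamma$-a.e., for some $\delta>0$.
The measure $\tilde\eta:=\rho_0(x_0)^{-1}\gamma$ has first marginal $\lambda\leq\mm$, and its second marginal has bounded density.

Among the measures $\eta$ on $\Gamma$ with first marginal $\lambda$ and second marginal of the form $r\mm$, we choose one that minimizes $\int r^2\,d\mm$.
It exists by compactness and semicontinuity.
Let $0\leq\eta'\leq\eta$, and let $\eta''$ be a measure on $\Gamma$ with the same first marginal as $\eta'$, whose second marginal has a density in $L^2(\mm)$.
Differentiating along $\eta+h(\eta''-\eta')$ at $h=0^+$, we find
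\begin{equation}\label{variation}
\int r(x_1)\,d\eta''\geq\int r(x_1)\,d\eta'.
\end{equation}

The function $\phi(b):=\sigma_{1/2}(k/N)^N(1+b^{1/N})^N$ is positive, increasing and concave. We claim that
\begin{equation}\label{compare}
\int J\,d\gamma\leq\int\phi(1/r(x_1))\,d\eta.
\end{equation}
We glue $\eta$ and $\tilde\eta$ along $\lambda$, obtaining a measure $\omega$ in the variables $(x_0,x_1,\tilde x_1)$.
Then $r(\tilde x_1)\geq r(x_1)>0$ holds $\omega$-a.e.
Otherwise the two projections of the restriction of $\omega$ to $\{r(\tilde x_1)<r(x_1)\}$ would violate \eqref{variation}.
Put $b:=1/r(x_1)$ and $\tilde b:=\rho_0(x_0)/\rho_1(\tilde x_1)$, so that $\int J\,d\gamma=\int\phi(\tilde b)\,d\omega$.
The $\tilde x_1$-marginal of $\tilde b\,\omega$ is at most $\mm$, and $\phi'$ is decreasing. Therefore
$$\int\phi'(b)\,\tilde b\,d\omega\leq\int\phi'(1/r(\tilde x_1))\,\tilde b\,d\omega\leq\int_{\{r>0\}}\phi'(1/r)\,d\mm=\int\phi'(b)\,b\,d\omega.$$
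These integrals are finite because $\phi'(1/r)\leq C(1+r)$.
Integrating the inequality $\phi(\tilde b)\leq\phi(b)+\phi'(b)(\tilde b-b)$ we obtain \eqref{compare}.

Fix $\theta>1$. For $j\in\Z$ let $\eta_j$ be the restriction of $\eta$ to $\{\theta^{j-1}<r(x_1)\leq\theta^j\}$, and let $n_j$ be its mass. We ignore the indices with $n_j=0$.
The marginals of $\eta_j/n_j$ have densities bounded by $1/n_j$ and $\theta^j/n_j$.
By \eqref{standing} they have a midpoint $\nu_j\ll\mm$ whose density is positive on a set $Z_j$ with
\begin{equation}\label{levels}
\mm(Z_j)\geq n_j\phi(\theta^{-j})\geq\theta^{-1}\int\phi(1/r(x_1))\,d\eta_j.
\end{equation}
Let $\omega_j$ be the law of a triple $(x_0,z,x_1)$ satisfying \eqref{triple} for this midpoint.
Since $\Gamma$ is saturated, $(x_0,x_1)\in\Gamma$ almost surely, so we can take $Z_j\subset\Mid(\Gamma)$.
We replace each $\eta_j$ by $n_j$ times the law of $(x_0,x_1)$ under $\omega_j$.
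The marginals do not change, so $\eta=\sum_j\eta_j$ is still a minimizer and \eqref{variation} remains valid.

Suppose that $\mm(Z_i\cap Z_j)>0$ for some $i<j$. Then $\xi:=\min\{n_i\nu_i,n_j\nu_j\}$ is a nonzero measure.
Let $z$ be distributed according to $\xi$.
Given $z$, choose $(x_0,x_1)$ and $(x_0',x_1')$ according to the conditional laws of $\omega_j$ and of $\omega_i$, respectively.
The distribution $\eta'$ of $(x_0,x_1)$ is at most $\eta_j$.
The distribution $\eta''$ of $(x_0,x_1')$ is concentrated on $\Gamma$ by Lemma \ref{lemma:sat}(b), and its second marginal is at most $r\mm$.
But $r(x_1')\leq\theta^i<r(x_1)$, which contradicts \eqref{variation}.

So the sets $Z_j$ are essentially disjoint. We sum \eqref{levels} over $j$, use \eqref{compare}, and let $\theta\downarrow1$.
\end{proof}

We now pass from volumes to densities. The excess functionals $\int(\rho-c)_+\,d\mm$ that appear in the proof were used by Rajala \cite{RajalaDens}.

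\begin{proposition}\label{prop:major}
Assume \eqref{standing}, and let $\gamma$ be a probability measure on $\Gamma$ with marginals $\mu_0=\rho_0\mm$ and $\mu_1=\rho_1\mm$.
Then $\mu_0,\mu_1$ have a midpoint $\rho\mm$ such that
\begin{equation}\label{major}
\int_XU(\rho)\,d\mm\leq\int J\,U(1/J)\,d\gamma\qquad\text{for every }U\in\mathscr U.
\end{equation}
\end{proposition}
\begin{proof}
Let $Z:=\Mid(\Gamma)$. Let $T$ be the compact set of the triples $(x_0,z,x_1)$ such that $(x_0,x_1)\in\Gamma$ and $z$ is a $\frac12$-point of this pair.
The probability measures on $T$ with first and third marginals $\mu_0,\mu_1$ form a nonempty compact convex set $\Pi$.
Their middle marginals are midpoints of $\mu_0,\mu_1$. We claim that some $\omega\in\Pi$ satisfies
\begin{equation}\label{linear}
\int h(z)\,d\omega\leq c\int_Zh\,d\mm+\int(1-cJ)_+\,d\gamma\qquad\forall\,c\geq0,\quad\forall\,h\in C(Z;[0,1]).
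\end{equation}
If not, by compactness finitely many of these inequalities have no common solution in $\Pi$.
By separation in finite dimension, a convex combination of them then fails on the whole of $\Pi$.
So it is enough to prove that
\begin{equation}\label{combination}
\min_{\omega\in\Pi}\int h(z)\,d\omega\leq\sum_ip_ic_i\int_Zh_i\,d\mm+\int J\,U(1/J)\,d\gamma,
\end{equation}
where $(p_i)$ is a finite probability vector, $c_i\geq0$, $h_i\in C(Z;[0,1])$, and
$$h:=\sum_ip_ih_i,\qquad U(r):=\sum_ip_i(r-c_i)_+.$$

We apply the Kantorovich duality \cite[Theorem 5.10]{Villani} to the lower semicontinuous cost $\min\{h(z):(x_0,z,x_1)\in T\}$, which is $+\infty$ outside $\Gamma$.
The left side of \eqref{combination} is then the supremum of $\int f\,d\mu_0+\int g\,d\mu_1$ over the bounded continuous $f,g$ such that $f(x_0)+g(x_1)\leq h(z)$ on $T$.
Fix such $f,g$. For $z\in Z$ let $F(z)$ and $G(z)$ be the maxima of $f(x_0)$ and of $g(x_1)$ over the triples of $T$ with middle point $z$.
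The functions $F,G$ are upper semicontinuous.
By Lemma \ref{lemma:sat}(b) the two maxima are attained by one and the same triple, so $F+G\leq h$.

For $s,s'\in\R$ the set $\{F\geq s,\,G\geq s'\}$ contains the $\frac12$-points of the pairs of $\Gamma\cap(\{f\geq s\}\times\{g\geq s'\})$.
Lemmas \ref{lemma:sat}(a) and \ref{lemma:volume} give
$$\mm(\{F\geq s,\,G\geq s'\})\geq\int_{\{f(x_0)\geq s,\,g(x_1)\geq s'\}}J\,d\gamma.$$
Taking $s'=a-s$ and integrating over $s\in\R$, we obtain
\begin{equation}\label{layer}
\int_Z(h-a)_+\,d\mm\geq\int_Z(F+G-a)_+\,d\mm\geq\int(f(x_0)+g(x_1)-a)_+\,J\,d\gamma
\end{equation}
for every $a\in\R$.

Let $U^*(v):=\sup_{r\geq0}(vr-U(r))$. On $(-\infty,1]$ this function is finite, convex and piecewise affine, and it vanishes for $v\leq0$.
So on this half-line it is a nonnegative combination of functions $(v-a)_+$.
We have $h\leq1$ on $Z$ and $f(x_0)+g(x_1)\leq1$ on $\Gamma$.
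Moreover $U^*(h)\leq\sum_ip_ic_ih_i$, because $h_ir-(r-c_i)_+\leq c_ih_i$.
Young's inequality $v\leq JU^*(v)+JU(1/J)$ and \eqref{layer} now give
\begin{align*}
\int f\,d\mu_0+\int g\,d\mu_1-\int J\,U(1/J)\,d\gamma&\leq\int U^*(f(x_0)+g(x_1))\,J\,d\gamma\\
&\leq\int_ZU^*(h)\,d\mm\leq\sum_ip_ic_i\int_Zh_i\,d\mm.
\end{align*}
This proves \eqref{combination}, and hence the claim.

Let $\mu$ be the middle marginal of a solution of \eqref{linear}. Taking the supremum over $h$ we get
$$(\mu-c\mm)_+(Z)\leq\int(1-cJ)_+\,d\gamma\qquad\forall\,c\geq0.$$
Since $J>0$, letting $c\to\infty$ shows that $\mu=\rho\mm$.
Thus \eqref{major} holds for $U(r)=(r-c)_+$. It is an equality for linear $U$, so it holds for every $U\in\mathscr U$ with finitely many affine pieces.
A general $U\in\mathscr U$ is the increasing limit of maxima $U_n$ of finitely many affine functions.
We apply \eqref{major} to $U_n-U_n(0)$.
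Since $U_n(0)\to0$ and $\int J\,d\gamma\leq\mm(Z)<+\infty$, we conclude by monotone convergence.
\end{proof}

\begin{theorem}\label{th:equiv}
Let $K\in\R$ and $1<N<\infty$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\CD^e(K,N)$;
\item[(ii)] $\CD^*(K,N)$;
\item[(iii)] $\BM(K,N)$.
\end{itemize}
If $K=0$, they are also equivalent to:
\begin{itemize}
\item[(iv)] any $\mu_0,\mu_1\ll\mm$ with bounded support are joined by a geodesic $\mu_t=\rho_t\mm$ such that, for all $U\in\mathcal{DC}_N$ and $t\in(0,1)$,
$$\int_XU(\rho_t)\,d\mm\leq(1-t)\int_XU(\rho_0)\,d\mm+t\int_XU(\rho_1)\,d\mm.$$
\end{itemize}
\end{theorem}

\begin{proof}
{\bf Step 1. (The easy implications)}
For $\mu=\rho\mm$, Jensen's inequality gives
$$e^{-\Ent(\mu)/N}\leq R_N(\mu)\leq\mm(\{\rho>0\})^{1/N}.$$
If $\mu_i\leq C_i\mm$ then $\Ent(\mu_i)\leq\log C_i$, so (i) implies (iii).
By the convexity of $\sigma_{1/2}$, (ii) also implies (iii).
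If $K=0$ then (iv) implies (ii), because $-r^{1-1/N'}$ belongs to $\mathcal{DC}_N$ for $N'\geq N$.
From now on we assume (iii).

{\bf Step 2. (Geodesics with constant coefficients)}
Let $\Gamma,k,\mu_0,\mu_1$ be as in Proposition \ref{prop:major}, and let $\mu_{1/2}$ be the midpoint found there.
By \eqref{identity} and \eqref{monotone}, the function \eqref{defJ} does not increase when $N$ is replaced by $N'\geq N$.
Hence \eqref{major} with $U(r)=-r^{1-1/N'}$ gives
$$R_{N'}(\mu_{1/2})\geq\int J^{1/N'}\,d\gamma\geq\sigma_{1/2}(k/N')\big(R_{N'}(\mu_0)+R_{N'}(\mu_1)\big).$$
If the entropies $E_0,E_1$ are finite, the choice $U(r)=r\log r$, together with \eqref{identity} and Jensen's inequality, gives
\begin{equation}\label{constmid}
\Ent(\mu_{1/2})\leq-\int\log J\,d\gamma\leq\frac{E_0+E_1}2-\Lambda_N(E_0-E_1,k).
\end{equation}
If $k=0$, then $J^{1/N}$ is the arithmetic mean of $\rho_0^{-1/N}$ and $\rho_1^{-1/N}$, and \eqref{major} gives the inequalities of (iv) at $t=1/2$.

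The pairs $(\mu_0,\mu_{1/2})$ and $(\mu_{1/2},\mu_1)$ are coupled on the saturated sets $\Gamma^{0,1/2}$ and $\Gamma^{1/2,1}$, where $K\sfd^2\geq k/4$.
So we can iterate, as in the proof of Lemma \ref{lemma:mid}.
We obtain a single geodesic that satisfies
\begin{equation}\label{constR}
R_{N'}(\mu_t)\geq\sigma_{1-t}(k/N')R_{N'}(\mu_0)+\sigma_t(k/N')R_{N'}(\mu_1)\qquad\forall\,N'\geq N,
\end{equation}
and, if $E_0,E_1$ are finite, \eqref{constmid} and
\begin{equation}\label{constE}
\Ent(\mu_t)\leq(1-t)E_0+tE_1-\tfrac k2t(1-t).
\end{equation}
Letting $N'\to\infty$ in \eqref{constR} we see that $\mu_t\ll\mm$.
If $k=0$ the geodesic also satisfies the inequalities of (iv).
When $K=0$ we can always take $k=0$, so (iv) is proved.

{\bf Step 3. (Continuity at the endpoints)}
Let $\mu_0,\mu_1\ll\mm$ have bounded support and distance $W$, and let $\Gamma$ be a saturated set carrying their optimal plans.
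Let $(\mu_t)$ be the geodesic of Step 2 for $k:=-|K|\max_\Gamma\sfd^2$. We claim that, as $\eps\downarrow0$,
\begin{equation}\label{strong}
\rho_\eps\to\rho_0\quad\text{and}\quad\rho_{1-\eps}\to\rho_1\qquad\text{in }L^1(\mm).
\end{equation}
By \eqref{constR} we have $\liminf R_N(\mu_\eps)\geq R_N(\mu_0)$, and by semicontinuity $\limsup R_N(\frac12(\mu_\eps+\mu_0))\leq R_N(\mu_0)$.
With $a:=1-1/N$, it follows that the nonnegative functions
$$\Big(\frac{\rho_\eps+\rho_0}2\Big)^a-\frac{\rho_\eps^a+\rho_0^a}2$$
tend to $0$ in $L^1(\mm)$.
For a fixed value of $\rho_0$, this expression vanishes only when $\rho_\eps=\rho_0$, and it diverges as $\rho_\eps\to\infty$.
Hence every sequence $\eps\downarrow0$ has a subsequence along which $\rho_\eps\to\rho_0$ a.e., and Scheff\'e's lemma gives convergence in $L^1(\mm)$.
The other endpoint is treated in the same way.

If $E_0,E_1$ are finite, then \eqref{constE} and semicontinuity also show that $E_t=\Ent(\mu_t)$ is finite, and continuous at $t=0$ and $t=1$.

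{\bf Step 4. (Splitting according to the length)}
Fix $\eps\in(0,1/2)$. Representing $(\mu_t)$ by a random geodesic, we see that $\mu_\eps$ and $\mu_{1-\eps}$ are the marginals of a plan $\gamma_\eps$ on the saturated set $\Gamma_\eps:=\Gamma^{\eps,1-\eps}$.
For $t\in[0,1]$, a $t$-point of a pair of $\Gamma_\eps$ is an $(\eps+t(1-2\eps))$-point of a pair of $\Gamma$.
By Lemma \ref{lemma:sat}(b), for each $t\in[0,1]$, endpoints included,
\begin{equation}\label{length}
\text{pairs of $\Gamma_\eps$ with a common $t$-point have the same length.}
\end{equation}

We write $\gamma_\eps$ as a finite sum $\sum_jn_j\gamma^j$, where $n_j>0$ and $\gamma^j$ is the normalized restriction of $\gamma_\eps$ to $\{j\eps\leq\sfd^2<(j+1)\eps\}$.
By \eqref{length} with $t=0$, the set $\Gamma_\eps\cap\{j\eps\leq\sfd^2\leq(j+1)\eps\}$ has the form $\Gamma_\eps\cap(A\times X)$ with $A$ compact. So it is saturated.
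On this set the constant $k_j:=\min\{Kj\eps,K(j+1)\eps\}$ satisfies
$$K\sfd^2-|K|\eps\leq k_j\leq K\sfd^2.$$
Applying \eqref{bm} to a restriction of $\gamma^j$ whose marginals have bounded densities, we see that $k_j<N\pi^2$.

Let $(\nu_t^j)$ be the geodesic of Step 2 between the marginals of $\gamma^j$, with constant $k_j$.
By the convexity of $W_2^2$ and the optimality of $\gamma_\eps$, the curve $\mu^\eps_t:=\sum_jn_j\nu^j_t$ is a geodesic from $\mu_\eps$ to $\mu_{1-\eps}$.
A random geodesic representing $(\nu^j_t)$ has its endpoints in $\Gamma_\eps$.
By \eqref{length} with $t=0$, its squared length lies in $[j\eps,(j+1)\eps)$.
Using \eqref{length} again, we see that for every $t\in[0,1]$ the measures $\nu_t^j$ are mutually singular. Consequently
$$R_{N'}(\mu^\eps_t)=\sum_jn_j^{1-1/N'}R_{N'}(\nu^j_t),\qquad\Ent(\mu^\eps_t)=\sum_jn_j\big(\Ent(\nu^j_t)+\log n_j\big).$$
With $\kappa_\eps:=(K\sfd^2-|K|\eps)/N'$, inequality \eqref{constR} yields
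\begin{equation}\label{epsR}
R_{N'}(\mu^\eps_t)\geq\int\Big[\sigma_{1-t}(\kappa_\eps)\rho_\eps(x_0)^{-1/N'}+\sigma_t(\kappa_\eps)\rho_{1-\eps}(x_1)^{-1/N'}\Big]\,d\gamma_\eps.
\end{equation}
If $E_0,E_1$ are finite, \eqref{constmid} and the convexity of $\Lambda_N$ yield
\begin{equation}\label{epsE}
\Ent(\mu^\eps_{1/2})\leq\frac{E_\eps+E_{1-\eps}}2-\Lambda_N\Big(E_\eps-E_{1-\eps},\sum_jn_jk_j\Big).
\end{equation}

{\bf Step 5. (Conclusion)}
All the measures above are supported in a fixed compact set.
Along a sequence $\eps\downarrow0$, the geodesics $\mu^\eps$ converge uniformly to a geodesic $\bar\mu$ from $\mu_0$ to $\mu_1$, and $\gamma_\eps$ converges to an optimal plan $\gamma$.
Moreover $\sum_jn_jk_j\to KW^2$.
If $E_0,E_1$ are finite, Step 3 and \eqref{epsE} show that $\bar\mu_{1/2}$ satisfies \eqref{midineq}.
Condition (i) then follows from Lemma \ref{lemma:mid}.

For every $\delta>0$, Lusin's theorem gives a continuous function $\hat\rho$ with $\mu_0(\{\hat\rho\neq\rho_0\})<\delta$.
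By \eqref{strong} we have $\limsup\mu_\eps(\{|\rho_\eps-\hat\rho|>\delta\})\leq\delta$, and the same argument applies at the other endpoint.
It follows that the law of $(x_0,x_1,\rho_\eps(x_0),\rho_{1-\eps}(x_1))$ under $\gamma_\eps$ converges narrowly to the law of $(x_0,x_1,\rho_0(x_0),\rho_1(x_1))$ under $\gamma$.
The integrand in \eqref{epsR} is a nonnegative lower semicontinuous function of these four variables and of $\eps$, while $R_{N'}$ is upper semicontinuous.
Therefore $\bar\mu$ and $\gamma$ satisfy \eqref{cdstar} for all $t\in(0,1)$ and $N'\geq N$. This proves (ii).
\end{proof}

\begin{corollary}\label{cor:renyi}
Let $X$ and $Y$ be complete separable metric spaces with locally finite measures, satisfying $\CD^*(K,N_1)$ and $\CD^*(K,N_2)$ with $1<N_1,N_2<\infty$.
Then $X\times Y$ satisfies $\CD^*(K,N_1+N_2)$.
In particular, the product of a $\CD(0,N_1)$ space and a $\CD(0,N_2)$ space satisfies $\CD(0,N_1+N_2)$, both in Sturm's formulation and in the formulation {\rm(iv)} of Theorem \ref{th:equiv}.
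\end{corollary}
\begin{proof}
We replace $X$ and $Y$ by the supports of their measures. The assumptions of this section then hold for $X$, $Y$ and $X\times Y$.
By Theorem \ref{th:equiv} the factors satisfy $\CD^e(K,N_1)$ and $\CD^e(K,N_2)$.
By Theorem \ref{th:main} the product satisfies $\CD^e(K,N_1+N_2)$, and we apply Theorem \ref{th:equiv} to it.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGSbook} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{AGSheat} L. Ambrosio, N. Gigli and G. Savar\'e, Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below, \emph{Invent. Math.} 195 (2014), 289--391.
\bibitem{AGSrcd} L. Ambrosio, N. Gigli and G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, \emph{Duke Math. J.} 163 (2014), 1405--1490.
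\bibitem{AGSbe} L. Ambrosio, N. Gigli and G. Savar\'e, Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds, \emph{Ann. Probab.} 43 (2015), 339--404.
\bibitem{BS} K. Bacher and K.-T. Sturm, Localization and tensorization properties of the curvature-dimension condition for metric measure spaces, \emph{J. Funct. Anal.} 259 (2010), 28--56.
\bibitem{DS} Q. Deng and K.-T. Sturm, Localization and tensorization properties of the curvature-dimension condition for metric measure spaces, II, \emph{J. Funct. Anal.} 260 (2011), 3718--3725.
\bibitem{DE} P. Dupuis and R. S. Ellis, \emph{A weak convergence approach to the theory of large deviations}, Wiley, 1997.
\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, \emph{Invent. Math.} 201 (2015), 993--1071.
\bibitem{Fujishige} S. Fujishige, Lexicographically optimal base of a polymatroid with respect to a weight vector, \emph{Math. Oper. Res.} 5 (1980), 186--196.
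\bibitem{Kechris} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{Leonard} C. L\'eonard, A survey of the Schr\"odinger problem and some of its connections with optimal transport, \emph{Discrete Contin. Dyn. Syst.} 34 (2014), 1533--1574.
\bibitem{Lisini07} S. Lisini, Characterization of absolutely continuous curves in Wasserstein spaces, \emph{Calc. Var. Partial Differential Equations} 28 (2007), 85--120.
\bibitem{Lisini16} S. Lisini, Absolutely continuous curves in extended Wasserstein-Orlicz spaces, \emph{ESAIM Control Optim. Calc. Var.} 22 (2016), 670--687. The numbering refers to the arXiv version (2014).
\bibitem{LV} J. Lott and C. Villani, Ricci curvature for metric-measure spaces via optimal transport, \emph{Ann. of Math.} 169 (2009), 903--991.
\bibitem{Magnabosco} M. Magnabosco, Example of an highly branching CD space, \emph{J. Geom. Anal.} 32 (2022).
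\bibitem{MPR} M. Magnabosco, L. Portinale and T. Rossi, The strong Brunn--Minkowski inequality and its equivalence with the CD condition, arXiv preprint (2022).
\bibitem{RajalaDens} T. Rajala, Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm, \emph{J. Funct. Anal.} 263 (2012), 896--924.
\bibitem{RajalaLG} T. Rajala, Failure of the local-to-global property for $CD(K,N)$ spaces, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 15 (2016), 45--68.
\bibitem{RS} T. Rajala and K.-T. Sturm, Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces, \emph{Calc. Var. Partial Differential Equations} 50 (2014), 831--846.
\bibitem{Sturm1} K.-T. Sturm, On the geometry of metric measure spaces. I, \emph{Acta Math.} 196 (2006), 65--131.
\bibitem{Sturm2} K.-T. Sturm, On the geometry of metric measure spaces. II, \emph{Acta Math.} 196 (2006), 133--177.
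\bibitem{Villani} C. Villani, \emph{Optimal transport. Old and new}, Springer, 2009.
\end{thebibliography}
\end{document}
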